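\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathsf D}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\stackrel{c}{\hookrightarrow}}

\begin{document}
\title{Spaces of Lipschitz functions over Lie groups and their nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the connected Lie groups $G$ for which $\Lip_0(G)\simeq\Lip_0(\Gamma)$, where $\Gamma$ is a net in $G$, e.g.\ a cocompact lattice. Apart from $\R$ and $\R^2$, the nontrivial ones are exactly those which are neither Gromov hyperbolic nor quasi-isometric to the plane.

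Moreover, infinite nets in connected Lie groups give only three spaces $\Lip_0(\Gamma)$ and three Lipschitz-free spaces, namely those of $\Z$, $\Z^2$ and $\Z^3$.
\end{abstract}
\maketitle

\section*{Introduction}
Candido, C\'uth and Doucha \cite{CCD} proved that $\Lip_0(\Z^d)\simeq\Lip_0(\R^d)$ and, more generally, that $\Lip_0(\Gamma)\simeq\Lip_0(G)$ whenever $\Gamma$ is a lattice in a Carnot group $G$. Their proof shrinks the lattice by the dilations of $G$, and so it does not reach even all nilpotent groups. Here we decide for every connected Lie group whether the conclusion holds.

\subsection*{Spaces of Lipschitz functions.}
For a pointed metric space $M$, we write $\Lip_0(M)$ for the Banach space of real Lipschitz functions vanishing at the base point, and $\F(M)$ for its predual, the Lipschitz-free space. Their isomorphic classification is surveyed by Aliaga \cite{A}, who lists as open whether $\Z^m$ and $\Z^n$ give the same spaces for any distinct $m,n\ge2$. Naor and Schechtman \cite{NS} showed that $\Lip_0(\Z^2)\not\simeq\ell_\infty$, and Gartland \cite{G} showed that $\F(\Gamma)\simeq\ell_1$ for infinite hyperbolic groups. For nets in Banach spaces see \cite{AM}.

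Below, Lie groups carry left-invariant Riemannian metrics, and compact groups count as hyperbolic.

\begin{thmA}
Let $\Gamma$ be a net in a nontrivial connected Lie group $G$. Then $\Lip_0(\Gamma)\simeq\Lip_0(G)$ if and only if either $G$ is $\R$ or $\R^2$, or $G$ is neither Gromov hyperbolic nor quasi-isometric to $\R^2$.
\end{thmA}

This covers every finitely generated torsion-free nilpotent group with its Mal'cev closure. It also covers groups of exponential growth, such as cocompact lattices in $\mathrm{Sol}$ or in $\mathrm{SL}_3(\R)$. It follows from a classification.

\begin{thmB}
Let $\Gamma$ be a net in a noncompact connected Lie group $G$. Put $d=1$ if $G$ is hyperbolic, $d=2$ if $G$ is quasi-isometric to $\R^2$, and $d=3$ otherwise. Then
\[\F(\Gamma)\simeq\F(\Z^d)\quad\text{and}\quad\Lip_0(\Gamma)\simeq\Lip_0(\Z^d).\]
The three spaces $\Lip_0(\Z^d)$, $d=1,2,3$, are mutually non-isomorphic.
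\end{thmB}

We identify the third space with Johnson's universal space \cite{J} by studying liftings of Lipschitz maps. Several ideas are borrowed. The passage from Lipschitz to linear liftings is in the spirit of Godefroy and Kalton \cite{GK}. Obtaining rigidity by maximizing a derivative goes back to Preiss \cite{P}. Graphs are wired in $\R^3$ in \cite{ANN}, and our gluings follow Laakso \cite{L}. In the plane, the reduction to a weighted $L_2$ estimate is modelled on Bourgain's work on the disc algebra \cite{B}.

\subsection*{Preliminaries and notations}
A \emph{net} is a subset which is $\ep$-separated and $\delta$-dense for some $\ep,\delta>0$. We write $Y\co X$ if $Y$ is isomorphic to a complemented subspace of $X$, and $\hat\Phi$ for the linearization of a Lipschitz map $\Phi$. Let $(E_n)$ be Banach--Mazur dense among finite-dimensional spaces. Put $C_1=\bigoplus_{\ell_1}E_n$ and $C_\infty=C_1^*$. We use the following known facts.

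\begin{enumerate}[(P1)]
\item If the balls of $M$ are finite, then $\F(M)\co C_1$ \cite[Lemma 4.2]{Kal}. If $M$ is separable, then $\Lip_0(M)\co C_\infty$ \cite[Lemma 1.3]{CCD}. In either case, by Pe\l czy\'nski's method, the opposite complementation gives an isomorphism.
\item All nets in an unbounded separable metric space have isomorphic free spaces \cite[Proposition 5]{HN}. Hence this isomorphism class is a quasi-isometry invariant.
\item Suppose $M$ has finite Nagata dimension and $A\subset M'$ embeds into $M$ with distortion $D$. Then $\F(A)$ is $C(M,D)$-complemented in $\F(M')$ \cite{LS}. One may take for $M$ any finite product of doubling spaces, trees and real hyperbolic spaces.
\item If $\Gamma$ is a net in a Carnot group $G$ with its Carnot--Carath\'eodory metric, then $\Lip_0(\Gamma)\simeq\Lip_0(G)\simeq\bigoplus_{\ell_\infty}\Lip_0(G)$ \cite{CCD}. Also $\F(B_{\R^d})\simeq\F(\R^d)\simeq\bigoplus_{\ell_1}\F(\R^d)$ \cite{Kau}.
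\end{enumerate}

We call $M$ \emph{rich} if there is $C$ such that every finite-dimensional normed space is $C$-isomorphic to a $C$-complemented subspace of $\bigoplus_{\ell_1}\F(M)$. By local reflexivity one may use $\bigoplus_{\ell_\infty}\Lip_0(M)$ instead. So richness passes from $M$ to $M'$ whenever $\Lip_0(M)\co\Lip_0(M')$.

Section 1 shows that four particular groups are rich, and Section 2 shows that the plane is not. Section 3 deduces the main theorems. We finish with some questions.

\section{Rigid liftings and four rich groups}

\begin{thm}\label{four}
The groups $\Z^3$, $H_3(\Z)$ (the Heisenberg group), $\Z\times F_2$ and $\Z_2\wr\Z$ are rich.
\end{thm}

Roughly speaking, we show that if all Lipschitz maps lift through a linear map $Q$, then they have liftings which are almost constant along certain lines. These lines are then used to wire an arbitrary graph.

\subsection{The models}
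A \emph{scheme} is a finite vector space $V$ over $\Z_2$ with a finite list of pairs $(v_\alpha,I_\alpha)$, where $v_\alpha\in V$ and $I_\alpha\subset[0,1]$ is a nondegenerate closed interval. We put $V_t=\operatorname{span}\{v_\alpha:t\in I_\alpha\}$ and require $V_0=V$. A scheme is a \emph{tree} if every $I_\alpha$ contains $0$.

Let $\Omega=\T^k\times[0,1]$, with last coordinate $t$. A \emph{model} consists of horizontal vector fields $X_1,\dots,X_{m-1}$, the vertical field $X_m=\partial_t$, and a class of allowed schemes:
\[\begin{array}{c|c|c|c}
&k&\text{horizontal fields}&\text{allowed schemes}\\\hline
\mathrm{(E)}&2&\partial_x,\ \partial_y&V=0\\
\mathrm{(N)}&2&\partial_x+t\partial_y&V=0\\
\mathrm{(T)}&1&\partial_x&\text{trees}\\
\mathrm{(S)}&0&\text{none}&\text{all}
\end{array}\]
Fix one model. Put $\nabla u=(X_1u,\dots,X_mu)$. A prime means that the last coordinate is dropped. Powers of normed spaces carry the maximum norm, and $\Omega\times V$ carries the uniform probability measure.

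Let $\Omega_V$ be $\Omega\times V$ with $(p,t,v)$ and $(p,t,\tilde v)$ identified whenever $v-\tilde v\in V_t$. We give it the path metric for which $\Lip(u)=\|\nabla u\|_\infty$, and a base point at height $0$. Removing the heights $0$, $1$ and the endpoints of the $I_\alpha$ leaves a manifold $\Omega_V^\circ$.

Fix a finite-dimensional normed space $E$. A \emph{block} is a map $\Phi:\Omega_V\to E$, with $V$ allowed, which is smooth on each sheet $\Omega\times\{v\}$ and vanishes near $t=0$ and $t=1$. Maps with different schemes are combined on the product scheme.

Let $\mathbf n=(n_1,\dots,n_m)\in\mathbb N^m$ and $n=n_m$. On the slab $j\le nt\le j+1$ define
\[\delta(p,t,v_0,\dots,v_{n-1})=(\tilde p,\,nt-j,\,v_j).\]
Here $\tilde p=(n_1x,n_2y)$ in (E), $\tilde p=(n_1x,n_1(ny-jx))$ in (N), and $\tilde p=n_1x$ in (T). Then $\delta$ sends $X_i$ to $n_iX_i$. Make $V^n$ an allowed scheme by giving its $j$-th factor the intervals $(j+I_\alpha)/n$, prolonged down to $0$ when $0\in I_\alpha$. For a block $\Phi$, the map $\Phi^{\mathbf n}=n^{-1}\Phi\circ\delta$ is again a block. We write $\Phi^{(n)}$ if all $n_i=n$. Averaging over the fibres of $\delta$ gives an operator $P$ from functions on $\Omega_{V^n}$ to functions on $\Omega_V$, and $PX_i=n_iX_iP$.

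\subsection{Rigid liftings}
Let $Q:Z\to E$ be a linear map, where $Z$ is a finite-dimensional normed space. For a block $\Phi$, let $M(\Phi)$ be the set of $A\in Z^m$ which have a \emph{witness}. This is a Lipschitz map $u:\Omega_V\to Z$ with
\[Qu=\Phi,\qquad\int X_mu=0,\qquad\|A+\nabla u\|_\infty\le1.\]
Since $\int\nabla u=0$, we have $\|A\|\le1$ and $\Lip(u)\le2$. So $M(\Phi)$ is compact and convex. When taking limits we normalize maps to vanish at the base point and pass to subsequences without comment.

\begin{lemma}\label{local}
Let $\Phi,\Psi_1,\dots,\Psi_r$ be blocks, let $V$ be the scheme of $\Phi$, and let $\kappa_j\in C_c^\infty(\Omega_V^\circ)$. Put $\Phi_n=\Phi+\sum_j\kappa_j\Psi_j^{(n)}$, and suppose that $A_n\in M(\Phi_n)$ for infinitely many $n$. Then some cluster point $A$ of $(A_n)$ lies in $M(\Phi)$ and has a witness $u$ with the following property: $A+\nabla u\in M(\Psi_j)$ a.e.\ on any open set where $\kappa_j=1$ and the other $\kappa_i$ vanish.
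\end{lemma}
\begin{proof}
Let $u_n$ witness $A_n$, and let $\bar u_n$ be its average over the added scheme variables. We may assume that $A_n\to A$ and $\bar u_n\to u$ uniformly. Then $u$ witnesses $A\in M(\Phi)$.

Let $\varphi\ge0$ be a test function on the open set in question, with $\int\varphi=1$. Let $P$ average over the fibres of the map onto the domain of $\Psi_j$, and put $v_n=nP(\varphi u_n)$. On the $i$-th slab, $u_n$ depends on the $i$-th scheme variable only up to $O(1/n)$, because that variable is collapsed at the bottom of the slab. The fibres equidistribute in $\Omega$. Hence $P\varphi\to1$ and $P(u_n\nabla\varphi)\to\int u\nabla\varphi=-\int\varphi\nabla u$ uniformly. Therefore
\[A+\int\varphi\nabla u+\nabla v_n=P\big(\varphi(A_n+\nabla u_n)\big)+o(1)\]
has norm at most $1+o(1)$. Also $\int X_mv_n=0$ and
\[Q\nabla v_n=P\nabla(\varphi\Phi)+(P\varphi)\nabla\Psi_j+o(1)\to\nabla\Psi_j.\]
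So a limit of the normalized $v_n$ witnesses $A+\int\varphi\nabla u\in M(\Psi_j)$. Lebesgue's differentiation theorem finishes the proof.
\end{proof}

For the rest of this subsection we assume that
\begin{equation}\label{L}
0\in M(\Phi)\quad\text{for every block with }\Lip(\Phi)\le2.
\end{equation}
Fix auxiliary Euclidean norms $|\cdot|$ on $E$ and $Z$. For $a\in E^m$, call a block \emph{$a$-admissible} if $\|a+\nabla\Phi\|_\infty<1$. For $b\in E^{m-1}$ with $\|b\|<1$, let $W(b)$ be the intersection of the projections $M(\Psi)'$ over all blocks $\Psi$ which are $(b,c)$-admissible for some $c$. This set is convex and contains $0$. Admissibility is an open condition, so $W$ has closed graph. Given $A'\in W(a')$, the function
\[\beta(c)=\inf_{\Psi\ (a',c)\text{-admissible}}\ \max\{|w|:(A',w)\in M(\Psi)\},\qquad\|c\|<1,\]
is upper semicontinuous for the same reason.

\begin{lemma}\label{insert}
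Let $\Phi$ be $a$-admissible and $A'\in W(a')$. Let $O_1,\dots,O_r\Subset\Omega_V^\circ$ be open sets with disjoint closures, and let $\Psi_j$ be $(a+\nabla\Phi(p))$-admissible for all $p\in\overline{O_j}$. Then some $A=(A',w)\in M(\Phi)$ with $|w|\ge\beta(a_m)$ has a witness $u$ such that
\begin{enumerate}[(i)]
\item $A'+\nabla'u\in W(a'+\nabla'\Phi)$ a.e.;
\item $A+\nabla u\in M(\Psi_j)$ a.e.\ on $O_j$, for $j\le r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the conditions ``$A'+\nabla'u\in M(\Psi)'$ a.e.\ on $O$'', where $O\Subset\Omega^\circ_V$ is open and, for some $c$, the block $\Psi$ is $(a'+\nabla'\Phi(p),c)$-admissible for all $p\in\overline O$. Together they imply (i) at Lebesgue points. They are closed under uniform convergence, as is (ii). By compactness it suffices to satisfy finitely many of them, given by $(O_j,\Psi_j,c_j)$ with $j>r$, and to satisfy (ii) up to an error $2\ep$.

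Choose cutoffs $0\le\kappa_j\le1$, equal to $1$ on $O_j$, on whose supports the admissibility persists. For $j\le r$ take the supports disjoint. Choose smooth functions $\tau_0$ and $\tau_j$ ($j>r$) from $\T$ to $[0,1]$ with disjoint supports, each equal to $1$ on some arc. The arc for $\tau_0$ should have length greater than $1-\ep$. Put $\tau_j=\tau_0$ for $j\le r$. Let $\sigma_j$ be a primitive of $\tau_j-\int\tau_j$, and set
\[\Phi_l=\Phi+\frac1l\sum_{j>r}\sigma_j(lt)\kappa_j\,(c_j-a_m-X_m\Phi),\qquad
\Phi_{l,n}=\Phi_l+\sum_j\kappa_j\tau_j(lt)\Psi_j^{(n)}.\]
Up to an error $2\ep+O(1/l)+O_l(1/n)$, each value of $a+\nabla\Phi_{l,n}$ is a convex combination of values of
\[a+\nabla\Phi,\qquad a+\nabla\Phi+\nabla\Psi_j\ \ (j\le r),\qquad(a'+\nabla'\Phi,c_j)+\nabla\Psi_j\ \ (j>r).\]
Hence $\Phi_{l,n}$ is $a$-admissible for small $\ep$ and $1\ll l\ll n$. So $M(\Phi_{l,n})$ contains some $(A',w)$ with $|w|\ge\beta(a_m)$.

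Lemma \ref{local} now gives witnesses $u_l$ of $(A',w_l)\in M(\Phi_l)$, with $|w_l|\ge\beta(a_m)$. They satisfy $(A',w_l)+\nabla u_l\in M(\Psi_j)$ a.e.\ on the part of $O_j$ where $lt$ lies in the arc of $\tau_j$. Let $(w,u)$ be a limit of $(w_l,u_l)$. Then (ii) holds up to $2\ep$.

For $j>r$, let $\varphi$ and $\omega$ be smooth probability densities supported in $O_j$ and in the arc of $\tau_j$. Horizontal derivatives annihilate $\omega(lt)$, so
\[\int\varphi\,\omega(lt)\nabla'u_l=-\int\omega(lt)\,u_l\nabla'\varphi\to\int\varphi\nabla'u.\]
Thus $A'+\int\varphi\nabla'u\in M(\Psi_j)'$, as required.
\end{proof}

\begin{prop}\label{rigid}
There is $K$ such that every block $\Phi$ with $\|X_m\Phi\|_\infty\le1/4$ has a continuous lifting $v:\Omega_V\to Z$ with the following properties.
\begin{enumerate}[(a)]
\item $\|X_mv\|_\infty\le2$ and $\int X_mv=0$.
\item $v$ is constant on each closed horizontal orbit on which $\Phi$ is constant.
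\item There is $w\in Z$ such that every full vertical segment $\gamma$ satisfies
\[\int_\gamma|X_mv|^2\le K\int_\gamma|X_m\Phi|^2-2\Big\langle w,\int_\gamma X_mv\Big\rangle.\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $q(b,B)=|B|^2-K|b|^2$. Take $K$ so large that $q(b,B)\ge0$ and $\|B\|\le1$ imply $\|b\|\le1/4$. Among pairs with $\|a'\|\le1/2$ and $A'\in W(a')$, maximize $(q(a_i,A_i))_{i<m}$ lexicographically. Comparison with $(0,0)$ gives $q(a_1,A_1)\ge0$.

In (E) we also have $q(a_2,A_2)\ge0$. Indeed, apply Lemma \ref{insert}, with $a_m=0$, to the block $l^{-1}\vartheta(t)\sigma(ly)a_2$. Here $l$ is large, $\vartheta$ is a cutoff, and $\sigma$ is periodic with $|d\sigma/dy|\le1$ and slope $-1$ on an arc. Averaging (i) over the region where $\vartheta=1$ and the slope is $-1$ gives a point $(A_1,B)\in W(a_1,0)$.

Thus $\|a'\|\le1/4$. Let $a_m$ maximize $\beta(c)^2-K|c|^2$ over $\|c\|\le1/2$. Again $\|a_m\|\le1/4$. Put
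\[R(p)=\beta(a_m)^2-K|a_m|^2+K|a_m+X_m\Phi(p)|^2\ \ge\ \beta(a_m+X_m\Phi(p))^2.\]
Fix $\eta>0$. For each $p$ there is an $(a',a_m+X_m\Phi(p))$-admissible block $\Psi$ such that $|z|^2<R(p)+\eta$ whenever $(A',z)\in M(\Psi)$. The same block works near $p$. So we can choose finitely many such blocks $\Psi_j$, working on disjoint closures of open sets $O_j\Subset\Omega_V^\circ$ of total measure greater than $1-\eta$.

If the ratios $s_i=n_i/n_m$ ($i<m$) are small, Lemma \ref{insert} applies to $\Phi^{\mathbf n}$ and the sets $\delta^{-1}O_j$. It gives $w$ and $u$. Put $v=n_mPu$. Then $Qv=\Phi$, (a) holds, $|w|\ge\beta(a_m)$, and by convexity, almost everywhere,
\begin{gather}
(A_i+s_iX_iv)_{i<m}\in W\big((a_i+s_iX_i\Phi)_{i<m}\big),\label{c1}\\
\big((A_i+s_iX_iv)_{i<m},\,w+X_mv\big)\in M(\Psi_j)\quad\text{on }O_j.\label{c2}
\end{gather}
Suppose $m>1$. By \eqref{c1} and maximality, $q(a_1+s_1X_1\Phi,A_1+s_1X_1v)\le q(a_1,A_1)$. As $v$ is continuous, this holds a.e.\ on every $X_1$-orbit. On a closed orbit $\gamma$ the linear terms integrate to zero, and so
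\begin{equation}\label{en}
\int_\gamma|X_1v|^2\le K\int_\gamma|X_1\Phi|^2.
\end{equation}

Consequently the maps $v$ are equicontinuous as $s_1\to0$. This is clear in (T), and in (E) with $s_2$ fixed. In (N), orbits at heights in $l^{-1}\Z$ have period $l$. Two points at Euclidean distance $d\le1/l$ are joined by vertical segments of total length $O(1/l)$ and two horizontal segments, at consecutive such heights, of length $O(ld)$. So their values differ by $O(1/l+l\sqrt d)$.

Let $s_1\to0$. Since $W$ has closed graph and convex values, the limit satisfies \eqref{c1} and \eqref{c2} with $s_1=0$. In (E), the second maximality now gives \eqref{en} for $X_2$, and we let $s_2\to0$. Then \eqref{c2} yields $|w+X_mv|^2\le R+\eta$ on $\bigcup O_j$.

Finally let $\eta\to0$. The estimates \eqref{en} persist and give (b). On every vertical segment we get
\[|w+X_mv|^2\le|w|^2-K|a_m|^2+K|a_m+X_m\Phi|^2,\]
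and integrating gives (c).
\end{proof}

\begin{lemma}\label{graph}
Let $S$ be a finite graph and let $f:S\to E$ have increments at most $1$ along edges. Then $f$ has a lifting to $Z$ with increments at most $21$ along edges.
\end{lemma}
\begin{proof}
Take rationals $0<\ep\ll\lambda\ll1$, and put $J=[\frac12,\frac12+\lambda]$. Let $\vartheta\in C_c^\infty(0,1)$ be a cutoff equal to $1$ on $[\frac14,\frac34]$. We shall build a map $\Phi_0$ into the convex hull of $f(S)$ with $\|X_m\Phi_0\|\le2/\ep$. Let $v$ be the lifting of $\Phi=\frac\ep{10}\vartheta\Phi_0$ given by Proposition \ref{rigid}.

A \emph{wire} is a full vertical segment on which $\Phi_0$ is constant. By (b) and continuity, $v$ does not depend on the torus variable near $t=0$ and $t=1$. So the increment $\int_\gamma X_mv$ depends only on the sheet of $\gamma$, and by (a) these increments have mean zero. In our constructions each of them is the increment of some wire. Hence (c) bounds their scalar products with $w$ from above by $O(\ep^2)$, and therefore also from below. By (c) again,
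\begin{equation}\label{wire}
v\text{ oscillates by }O(\ep\sqrt\lambda)\text{ over }J\text{ along each wire},
\end{equation}
with a constant independent of $\ep$ and $\lambda$.

\smallskip\noindent\textbf{Models (E) and (N).} Choose numbers $\xi_s$, $s\in S$, distinct modulo $\mathbb Q$. Put $b_s=(\xi_s,\xi_s)$ in (E) and $b_s=(0,\xi_s)$ in (N). Give each edge $ss'$ its own rational height $h$ inside $J$. Take the $X_1$-orbit through $(b_s,h)$ and the $X_{m-1}$-orbit through $(b_{s'},h+\ep)$. These orbits are closed, neither passes over another point $b_r$, and their projections to $\T^2$ intersect.

Let $F(t)$ be smooth and $2/\ep$-Lipschitz, with $F(h)=f(s)$ and $F(h+\ep)=f(s')$ for every edge. Using sufficiently narrow bumps $\psi_r$ at the points $b_r$, put
\[\Phi_0=\sum_r\psi_rf(r)+\Big(1-\sum_r\psi_r\Big)F(t).\]
There is a wire over each $b_s$, and $\Phi_0$ is constant on the chosen orbits. The two orbits of an edge are joined by a vertical segment of length $\ep$. So (a) and (b) give $\|v(b_s,h)-v(b_{s'},h+\ep)\|\le2\ep$.

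\smallskip\noindent\textbf{Model (T).} Put $h=\frac12+\frac\lambda2$ and $V=U\times\Z_2$. Each $e\in U$ labels an edge $e_0e_1$, and every edge occurs. Collapse $U$ on $[0,\frac12]$ and $\Z_2$ on $[0,h]$. Choose distinct $b_s\in\T$ and a smooth $g$ with $g(b_s)=f(s)$. Choose smooth maps $g_e:\T\to[f(e_0),f(e_1)]$ with $g_e(b_{e_i})=f(e_i)$.

On the sheet $(e,i)$ let $\Phi_0$ equal $g$ for $t\le\frac12$, $g_e$ at $t=h$, and $f(e_i)$ for $t\ge h+\ep$. In between, interpolate smoothly by convex combinations. This sheet has a wire over $b_{e_i}$. By the gluing and by (b),
\[v(b_{e_0},h,e,0)=v(b_{e_0},h,e,1),\qquad v(b_{e_1},h+\ep,e,1)=v(b_{e_0},h+\ep,e,1).\]
The right-hand sides differ by at most $2\ep$.

\smallskip\noindent\textbf{Model (S).} Repeat the last construction with $\T$ replaced by a further large factor of $V$. Collapse this factor on $[h+\ep,1]$ and on an initial interval where $\vartheta=0$. This gluing takes the place of (b).

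\smallskip
In all cases, \eqref{wire} shows that $s\mapsto\frac{10}\ep v(b_s,\frac12)$ is a lifting of $f$ with increments at most $20+O(\sqrt\lambda)$.
\end{proof}

\subsection{From liftings to projections}

\begin{prop}\label{compl}
In each model, every finite-dimensional space $E$ is $C$-isomorphic to a $C$-complemented subspace of a finite $\ell_1$-sum of spaces $\F(\Omega_V)$, where $C$ is absolute.
\end{prop}
\begin{proof}
We may assume that $B_E$ is the convex hull of $\pm e_1,\dots,\pm e_N$. Let $\mathcal K$ be the convex hull of the operators $\hat\Phi T$, where $\Phi:\Omega_V\to E$ is $1$-Lipschitz and $T:E\to\F(\Omega_V)$ has norm at most $1$. This set is symmetric and has nonempty interior. It suffices to show that $\mathrm{Id}/169\in\mathcal K$. So suppose that $\tr(BR)\le1$ for all $R\in\mathcal K$. We claim that $\tr B\le168$.

Since $\|T\|=\max_i\|Te_i\|$, the Hahn--Banach theorem applied to $T\mapsto\tr(B\hat\Phi T)$ gives, for each $\Phi$, functions $f_i$ with
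\[B\Phi=\sum_if_ie_i,\qquad\sum_i\Lip(f_i)\le\Lip(\Phi).\]
Let $Z=\{(e,z)\in E\times\R^N:Be=\sum z_ie_i\}$ and $Q(e,z)=e$. Consider the finitely many norms $\max(\|e\|/3,\max_i|z_i|/c_i)$, where the $c_i$ are positive multiples of $1/N$ with $\sum c_i\le4$. Every block with $\Lip(\Phi)\le3$ has $M(\Phi)\ne\emptyset$ for one of these norms. A witness is $(\Phi,(f_i))$ minus a linear function of $t$.

Given finitely many $2$-Lipschitz blocks $\Psi_j$, apply this to $\sum\kappa_j\Psi_j^{(n)}$ with disjointly supported cutoffs. By Lemma \ref{local}, one of the norms makes all $M(\Psi_j)$ nonempty. Hence one norm does so for all $2$-Lipschitz blocks. Half of that norm satisfies \eqref{L}.

Apply Lemma \ref{graph}, rescaled, to finite subsets of $E$, joining points at distance at most $r$. Pass to the limit over the subsets and then let $r\to0$. We obtain $42c_i$-Lipschitz functions $f_i$ on $E$ with $Be=\sum f_i(e)e_i$. Differentiating at a common point of differentiability gives $\tr B\le42\sum c_i\le168$.
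\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
In (E) and (N), the space $\Omega$ is locally bi-Lipschitz to subsets of the Carnot group $G=\R^3$, respectively $G=H_3(\R)$. A finite partition of unity and (P3) give $\Lip_0(\Omega)\co\bigoplus_{\ell_\infty}\Lip_0(G)$. We conclude by (P4).

In (T), $\Omega_V=\T\times Y$ for a finite metric tree $Y$ of diameter at most $2$. A partition of unity on $\T$ replaces it, at the cost of an absolute constant, by three copies of $[0,\frac12]\times Y$. After a small perturbation the copy of $E$ is supported on finite sets. These embed into $\Z\times F_2$ with bounded distortion, and (P3) applies.

For (S), write elements of $\Lambda=\Z_2\wr\Z$ as $(\omega,h)$. The generators move $h$ or switch $\omega_h$. Index the list of the scheme by $\Z/r\Z$. Put $v_i^n=v_{i\bmod r}$ if $i/n\in I_{i\bmod r}$, and $v_i^n=0$ otherwise. The map $\pi_n(\omega,h)=(h/n,\sum\omega_iv_i^n)$, with $h/n$ truncated to $[0,1]$, is $1/n$-Lipschitz from $\Lambda$ to $\Omega_V$. So $f\mapsto(nf\circ\pi_n)_n$ is a contraction from $\Lip_0(\Omega_V)$ to $\bigoplus_{\ell_\infty}\Lip_0(\Lambda)$.

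Conversely, given $1$-Lipschitz functions $g_n$, average $n^{-1}g_n(\omega,\lfloor nt\rfloor)$ over those $\omega$ supported in $[0,n]$ with $\sum\omega_iv_i^n=v$. The result is $1$-Lipschitz in $t$ up to $1/n$. For $t\in I_\alpha$ it changes by $O(r/n)$ when $v_\alpha$ is added to $v$. An ultralimit, normalized at the base point, therefore gives a contractive left inverse. So $\Lambda$ is rich.
\end{proof}

\section{Lipschitz spaces over the plane}

\begin{thm}\label{plane}
There are absolute constants $C,\gamma>0$ with the following property. Let $Q$ be a linear map from $Z=\ell_4^N$ to a Euclidean space $H$ with $Q(B_Z)\supset B_H$. Let $\sigma:\T^2\to(0,\infty)$ and $\Phi:\T^2\to H$ be smooth. Then $\Phi$ has a smooth lifting $U$ with
\[\int\sigma\|DU\|^2\le CN^{1/2-2\gamma}\int\sigma\|D\Phi\|^2.\]
\end{thm}

\begin{cor}\label{notrich}
The plane is not rich.
\end{cor}
\begin{proof}
Otherwise (P4) gives $T:\ell_2^n\to\F(\R^2)$ and $\Phi:\R^2\to\ell_2^n$ with $\hat\Phi T=\mathrm{Id}$ and with norms bounded independently of $n$. We perturb, rescale, cut off and mollify. Then $\Phi$ is smooth on $\T^2$ and $\tr(\hat\Phi T)\ge n/2$. Moreover, each $Tx$ is the divergence of a smooth field $\phi_x$ with $\int|\phi_x|\le C|x|$.

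By Kashin's theorem \cite{Kas} there is $J:\ell_2^n\to\ell_{4/3}^{2n}$ with $|x|\le\|Jx\|\le C|x|$. Put $Q=J^*$ and $q_i=Qe_i$. Averaging $\|Jx\|_1\le Cn^{1/4}|x|$ over Gaussian $x$ gives $\sum|q_i|\le Cn^{3/4}$. Take a smooth $\sigma>\sum|\phi_{q_i}|$ with $\int\sigma\le Cn^{3/4}$. Theorem \ref{plane} gives
\[n/2\le\sum_i\langle Tq_i,U_i\rangle\le\int\sigma\|DU\|\le Cn^{1-\gamma},\]
which fails for large $n$.
\end{proof}

\subsection{Smoothing the weight}
We pass to $\sigma$-harmonic coordinates, which form a diffeomorphism of $\T^2$ \cite{AN1,AN2}. The weight becomes a positive definite matrix field with divergence-free rows. It thus equals $\cof g$, where $g=D^2\chi$ and $\chi$ is quadratic plus periodic. We evolve it by
\[\dot\chi=\zeta:=\log\det D^2\chi.\]
This is the K\"ahler--Ricci flow on a complex torus. It exists for all $t\ge0$, and $g$ converges exponentially in $C^\infty$ to a constant positive definite matrix \cite{Cao}. This convergence justifies the integrations by parts in time below.

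Put $\mu=\det g$ and $L=g^{ij}\partial_{ij}=\mu^{-1}\operatorname{div}(\cof g\,\nabla\,\cdot\,)$. In this section $|\cdot|$ denotes the norm of the target space, and $|\nabla^kf|$ is the size of the Euclidean derivative $D^kf$ in a $g$-orthonormal frame. We write $\|\cdot\|$ for the norm of $L_2(\mu)$. At $t=0$, $\|\nabla f\|^2$ is the energy in Theorem \ref{plane}, up to an absolute factor. Since $\int\det D^2f=0$, scalar functions satisfy the classical Bernstein--Talenti identity $\|\nabla^2f\|=\|Lf\|$.

Let $b$ be a large absolute constant, fixed in Lemma \ref{hilb}. For $t\le T$ let $P_{t,T}f$ be the solution of $\dot u=-bLu$ with $u_T=f$.

\begin{lemma}\label{geom}
We have $|\nabla^3\chi|\le Ct^{-1/2}$ and $|\nabla^2\zeta|\le C/t$. For $f$ with values in any normed space, $k\le3$ and $t\le T/2$,
\[\|\nabla^kP_{t,T}f\|\le C_b\,t^{-k/2}(T/t)^C\|f\|.\]
\end{lemma}
\begin{proof}
Calabi's computation \cite[Section 2]{HW} gives $(\partial_t-L)S\le-cS^2$ for $S=|\nabla^3\chi|^2$. So $S\le C/t$ by the maximum principle.

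Fix $(p,t)$. By parabolic scaling and a linear change of variables, assume $t=1$ and $g(p,1)=I$. As long as $\frac12\le g(p,s)\le2$, the bound on $S$ controls $g^{\pm1}$, $D^3\chi$ and $\partial_sD\chi=D\zeta$ on a fixed ball around $p$. Difference quotients then give $|g(p,s)-I|\le C|s-1|^{1/2}$. So $g$ is uniformly elliptic and H\"older on a cylinder of fixed size. Schauder estimates bound all its derivatives on a smaller cylinder, and this gives the second estimate.

Let $u=P_{\cdot,T}f$. Applying the interior estimates to scalar projections of $u$, we bound $t^k|\nabla^ku|^2(p,t)$ by $C_b$ times the mean of $|u|^2$ over that cylinder. Since $g$ is comparable throughout each cylinder, Fubini's theorem reduces the claim to $k=0$. There $|u|\le P_{\cdot,T}|f|$ by the maximum principle, and scalar solutions satisfy $-\frac d{dt}\|u\|^2\le\frac Ct\|u\|^2$.
\end{proof}

\begin{lemma}\label{hilb}
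Let $b$ be large. If $f$ is a Hilbert-valued solution of $\dot f=\pm bLf$ and $w=Lf$, then
\begin{equation}\label{w}
\pm\frac d{dt}\|w\|^2\le-b\|\nabla w\|^2+\frac1{2t}\|w\|^2.
\end{equation}
For the sign $+$ we also have $b\int_0^\infty\|w\|^2dt\le\|\nabla f_0\|^2$.
\end{lemma}
\begin{proof}
We may take $f$ scalar. The form $\tau(e,f,h)=\int\cof D^2e\,(Df,Dh)$ is symmetric in its three arguments. As $\dot\zeta=L\zeta$, Lemma \ref{geom} gives
\[|\tau(\zeta,f,h)|\le Ct^{-1/2}\|w\|\|\nabla h\|,\qquad|\tau(\dot\zeta,f,f)|\le Ct^{-1}\|w\|^2.\]
Differentiating the identity $\int wh\mu=-\tau(\chi,f,h)$, we find
\[\frac d{dt}\|w\|^2=\mp2b\|\nabla w\|^2-2\tau(\zeta,f,w)-\int w^2\mu L\zeta.\]
The last two terms are at most $Ct^{-1/2}\|w\|\|\nabla w\|$ in modulus, and \eqref{w} follows.

For the sign $+$, put $I=\int\|w\|^2dt$. Multiplying \eqref{w} by $t$ gives $b\int t\|\nabla w\|^2dt\le2I$. Further, $2bI-\|\nabla f_0\|^2$ equals
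\[\int\tau(\zeta,f,f)\,dt=-\int t\big(\tau(\dot\zeta,f,f)+2b\,\tau(\zeta,f,w)\big)dt\le C\sqrt b\,I\le bI.\qedhere\]
\end{proof}

For $U:\T^2\times[0,\infty)\to Z$ put
\[e_U(t)=\|\nabla^2U\|^2+\|\dot U\|^2+t\|\nabla\dot U\|^2,\qquad\Lambda^2=\int_0^\infty e_U\,dt.\]

\begin{lemma}\label{ext}
There is $U$ with $QU_0=\Phi$ and $\Lambda\le CN^{1/4-\gamma}\|\nabla\Phi\|$. The maps $DU$, $\dot U$ and their spatial derivatives are bounded and decay exponentially in $t$.
\end{lemma}
\begin{proof}
Solve $\dot\Phi_t=bL\Phi_t$ with $\Phi_0=\Phi$. Let $c$ be the limit of $\Phi_t$, and put $f_T=-2bL\Phi_T$. Differentiating $P_{0,T}\Phi_T$ in $T$ gives $\Phi=c+\int_0^\infty P_{0,T}f_T\,dT$. By Lemma \ref{hilb}, $\int\|f_T\|^2dT\le C\|\nabla\Phi\|^2$.

Take a smooth right inverse $s$ of $Q$ which is linear near $0$ and satisfies $|s(x)|\le2|x|$ for $|x|\ge1$. For small $\ep$, the lifting $\tilde f=\ep s(f/\ep)$ obeys the same integral bound as $f$, with a larger $C$. Let $\eta$ be a cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
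\[U=s(c)+\int_0^\infty V^T\,dT,\qquad V^T_t=\eta(t/T)P_{t,T}\tilde f_T.\]
Then $QU_0=\Phi$, and the qualitative assertions follow from Schauder theory.

Let $a(t,T)^2$ be the mean of $e_{V^T}$ over $[t,2t]$. Lemma \ref{geom} gives
\[a(t,T)\le CT^{-1}(T/t)^C\|\tilde f_T\|.\]
For a Hilbert norm the exponent $C$ can be replaced by $1/4$: use Lemma \ref{geom} down to time $T/4$ and \eqref{w} below it. Since $Z$ is $N^{1/4}$-isomorphic to a Hilbert space, a weighted geometric mean of the two bounds gives
\[a(t,T)\le CN^{1/4-\gamma}\,T^{-1}(T/t)^{1/3}\|\tilde f_T\|.\]
By Minkowski's inequality, $\Lambda^2\le C\int_0^\infty(\int_t^\infty a(t,T)\,dT)^2dt$. As $1/3<1/2$, Hardy's inequality finishes the proof.
\end{proof}

\subsection{A trace inequality}
Theorem \ref{plane} follows from Lemma \ref{ext} and the next lemma.

\begin{lemma}
For $U$ as in Lemma \ref{ext} we have $\|\nabla U_0\|\le C\Lambda$.
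\end{lemma}
\begin{proof}
Let $z^*\in Z^*$ be the derivative of $|\cdot|^2$ at $z$. The map $z\mapsto z^*$ is Lipschitz with an absolute constant, and $z^*z=2|z|^2$. Put
\[\rho=\chi_{yy},\qquad\theta=-\chi_{xy}/\rho,\qquad\nu=\mu/\rho,\qquad\D=\partial_x+\theta\partial_y.\]
The frame $\nu^{-1/2}\D$, $\rho^{-1/2}\partial_y$ is $g$-orthonormal, and a dot between gradients denotes the $g$-product. Let $\{f,h\}=f_xh_y-f_yh_x$. Direct differentiation gives
\begin{gather*}
\D\rho=-\rho\theta_y,\quad\nu_y=-\rho\D\theta,\quad\dot\rho=\zeta_{yy},\quad\rho\dot\theta=-\D\zeta_y,\quad\dot\nu=\D\D\zeta-\zeta_y\D\theta,\\
\zeta_y\D f=\{f,\log\rho\}-\rho\nabla\theta\cdot\nabla f,\qquad f_y\D\zeta=\{\log\nu,f\}-\rho\nabla\theta\cdot\nabla f.
\end{gather*}
Put $F=\D U$, $G=U_y$ and $h=|G|^2$, so that $F_y=\D G+\theta_yG$. Integration by parts on $\T^2$ yields
\begin{align}
\frac d{dt}\int\rho|F|^2&=\int(\zeta_yG-\rho\dot U)\D F^*\notag\\
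&=\int G\{F^*,\log\rho\}-\rho\,G\nabla\theta\cdot\nabla F^*-\rho\,\dot U\D F^*,\label{f1}\\
\frac d{dt}\int\nu h&=-\int(G^*F_y-h\theta_y)\D\zeta+h\zeta_y\D\theta+\dot U(\nu G^*)_y\notag\\
&=\int\rho\,G^*\nabla\theta\cdot\nabla F-G^*\{\log\nu,F\}+h\{\zeta,\theta\}-\dot U(\nu G^*)_y,\label{f2}\\
\int\rho\dot\theta f&=\int\zeta_y\theta_yf-\rho\nabla\theta\cdot\nabla f.\label{f3}
\end{align}

Write $[f]^2=|\nabla f|^2+t|\dot f|^2$. By Lemma \ref{geom}, each of $[\log\rho]$, $[\log\nu]$ and $\sqrt{\rho/\nu}\,[\theta]$ is at most $Ct^{-1/2}$. Whenever $[l]\le Ct^{-1/2}$, we have
\begin{equation}\label{wente}
\Big|\iint f_1\{l,f_2\}\Big|\le C\iint\sqrt{\rho\nu}\,[f_1][f_2].
\end{equation}
Indeed, $I(t)=\int f_1\{l,f_2\}$ is alternating in its three arguments. So $\dot I=\int\dot f_1\{l,f_2\}+\dot l\{f_2,f_1\}+\dot f_2\{f_1,l\}$, and $\int I\,dt=-\int t\dot I\,dt$.

Put $\Theta^2=\iint\rho h[\theta]^2$ and $\Theta_0^2=\iint\rho h|\nabla\theta|^2$; both are finite. Expanding $D^2U$ and $D\dot U$ in our frame gives
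\[\iint\nu[G]^2+\rho|\nabla F-G\nabla\theta|^2+\rho\nu|\dot U|^2\le C\Lambda^2,\qquad\iint\rho[F]^2\le C(\Lambda^2+\Theta^2).\]
Integrate \eqref{f2} over $t>0$. The first term on the right contributes $2\Theta_0^2+O(\Lambda\Theta)$. By \eqref{wente} and $\nu_y=-\rho\D\theta$, the others contribute $O(\Lambda^2+\Lambda\Theta)$. Thus
\begin{equation}\label{second}
\int_{t=0}\nu|G|^2+2\Theta_0^2\le C\Lambda(\Lambda+\Theta).
\end{equation}
Next take $f=th\dot\theta$ in \eqref{f3} and integrate by parts in time:
\[\iint t\rho h\dot\theta^2=\iint th\zeta_y\theta_y\dot\theta-t\rho\dot\theta\,\nabla\theta\cdot\nabla h+\tfrac12\partial_t(t\rho hg^{ij})\theta_i\theta_j\le C\Theta_0(\Theta+\Lambda).\]
So $\Theta^2\le C\Theta_0(\Theta+\Lambda)$, and with \eqref{second} this gives $\Theta\le C\Lambda$. Finally, \eqref{f1} and \eqref{wente} give $\int_{t=0}\rho|F|^2\le C(\Lambda^2+\Theta^2)$. Since $\|\nabla U\|^2=\int\rho|F|^2+\nu|G|^2$, the lemma follows.
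\end{proof}

\section{Lipschitz spaces over Lie groups and their nets}

\begin{lemma}\label{johnson}
If a net $\Gamma$ in a noncompact connected Lie group $G$ is rich, then $\F(\Gamma)\simeq C_1$.
\end{lemma}
\begin{proof}
Take a much sparser net $\Gamma'$, which is rich by (P2). After a perturbation we can write $\mathrm{Id}_{E_n}=\sum_j\hat\Phi_{nj}T_{nj}$, a finite sum. Here $\Lip(\Phi_{nj})\le C$, $\sum_j\|T_{nj}x\|\le\|x\|$, and the $T_{nj}x$ are finitely supported measures of total mass zero on $\Gamma'$.

Any left translation followed by a nearest point map embeds $\Gamma'$ onto a Lipschitz retract of $\Gamma$, with uniform constants. So we may move each pair $(T_{nj},\Phi_{nj})$ into $\Gamma$, as far away as we like, and multiply $\Phi_{nj}$ by a wide cutoff. We thus arrange that different pairs are supported in disjoint balls. The sums $T:C_1\to\F(\Gamma)$ and $\Phi:\Gamma\to C_1$ then satisfy $\hat\Phi T=\mathrm{Id}$. Now apply (P1).
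\end{proof}

The next lemma uses averaging by an invariant mean; compare \cite{CD}.

\begin{lemma}\label{quot}
Let $K$ be a closed connected normal subgroup of a connected solvable Lie group $S$. If nets in $S/K$ are rich, then so are nets in $S$.
\end{lemma}
\begin{proof}
Take a net $\Gamma\subset S$ and a much sparser net $\Delta\subset S/K$, both containing the unit. Let $r$ and $r'$ be nearest point maps onto them, and let $\pi$ be the quotient map. Let $Y$ be the Banach space of functions on $S$ with
\[f(kg)=f(k)+f(g)\quad(k\in K),\qquad\sup_{g,g'}\frac{|f(g)-f(g')|}{d(g,g')+1}<\infty.\]
Locally bounded homomorphisms $K\to\R$ form a finite-dimensional space. So there is a projection $R$ of $Y$ onto the $K$-invariant functions.

Let $\mathfrak m$ be a right-invariant mean on $K$. For $f\in\Lip_0(\Gamma)$, the function $\bar f(g)=\mathfrak m_k\big(f(r(kg))-f(r(k))\big)$ belongs to $Y$. The operator $f\mapsto(R\bar f)|_\Delta$ is a left inverse of $h\mapsto h\circ r'\circ\pi|_\Gamma$. Hence $\Lip_0(\Delta)\co\Lip_0(\Gamma)$.
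\end{proof}

A simply connected solvable Lie group is \emph{triangulable} if its adjoint representation is triangular over $\R$. A group \emph{of Sol type} is $\R^2\rtimes\R$, where $\R$ acts by $\operatorname{diag}(e^{-\alpha t},e^{\alpha't})$ with $\alpha,\alpha'>0$.

\begin{lemma}\label{structure}
Let $S$ be triangulable, not hyperbolic and not $\R^2$. Then $S$ has as a quotient $\R^3$, $H_3(\R)$, $\R\times\mathrm{Aff}^+(\R)$ or a group of Sol type.
\end{lemma}
\begin{proof}
Let $\mathfrak n=[\mathfrak s,\mathfrak s]$ have codimension $r$ in the Lie algebra $\mathfrak s$. If $r\ge3$, we get $\R^3$.

If $r=2$, then $\mathfrak n\ne0$. Factor by an ideal of $\mathfrak s$ of codimension one in $\mathfrak n$. The quotient is three-dimensional with one-dimensional derived algebra, so it gives the second or the third group.

If $r=1$, then $\mathfrak s=\mathfrak n\rtimes_D\R$, and $D$ has nonzero real eigenvalues on $\mathfrak n/[\mathfrak n,\mathfrak n]$. If they all had one sign, so would the eigenvalues on $\mathfrak n$, and $S$ would be hyperbolic \cite{He}. So both signs occur, which gives a quotient of Sol type.
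\end{proof}

\begin{proof}[Proof of Theorem B]
The case $d=2$ is (P2). If $d=1$, then $G$ embeds quasi-isometrically into a real hyperbolic space \cite{BS}. So some net of $G$ embeds bi-Lipschitzly into a cocompact lattice of isometries of that space. The free space of the lattice is isomorphic to $\ell_1$ \cite{G}. By (P2) and (P3) we get $\F(\Gamma)\co\ell_1$, and hence $\F(\Gamma)\simeq\ell_1\simeq\F(\Z)$.

Let $d=3$. The group $G$ is quasi-isometric to a triangulable group \cite[Lemma 6.7]{Co}. By Lemma \ref{quot}, $\Gamma$ is rich provided that nets in the groups listed in Lemma \ref{structure} are rich. For the first two groups this is Theorem \ref{four}. For the other two, by (P2) and (P3), it suffices to embed quasi-isometrically a rich group of finite Nagata dimension.

The group $\mathrm{Aff}^+(\R)$ is a hyperbolic plane, so $\Z\times F_2$ embeds into the third group. In a group of Sol type, with metric $e^{2\alpha t}dx^2+e^{-2\alpha't}dy^2+dt^2$, take $l$ large and map $\Z_2\wr\Z$ by
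\[(\omega,h)\mapsto\Big(\sum_{i\le h}\omega_ie^{-\alpha li},\ \sum_{i>h}\omega_ie^{\alpha'li},\ lh\Big).\]
Generators move points by at most $l+2$. The word distance between $(\omega,h)$ and $(\omega',h')$ is comparable, up to an additive constant, to the diameter of $\{h,h'\}\cup\{i:\omega_i\ne\omega_i'\}$. The projection to the hyperbolic $(x,t)$-plane detects the least element of this set, and the projection to the $(y,t)$-plane detects the greatest. So the map is a quasi-isometric embedding, even into the product of the two planes. This also gives finite Nagata dimension.

Thus $\F(\Gamma)\simeq C_1\simeq\F(\Z^3)$ by Lemma \ref{johnson}. Neither $\Z$ nor $\Z^2$ is rich, by Corollary \ref{notrich} and (P3). Finally, $\Lip_0(\Z)\not\simeq\Lip_0(\Z^2)$ by \cite{NS}.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $k\le\dim G$, the group contains a bi-Lipschitz copy of a $k$-dimensional ball. So $\Lip_0(\Z^k)\co\Lip_0(G)$ by (P3) and (P4).

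If $\dim G\ge3$, it follows from (P1) that $\Lip_0(G)\simeq C_\infty$. Theorem B then gives the assertion, since nets in compact groups are finite.

The groups $\R$ and $\R^2$ are covered by (P4). The remaining groups are $\T$, $\T^2$, $\T\times\R$ and $\mathrm{Aff}^+(\R)$, all hyperbolic. The first two have finite nets. For the last two, $\Lip_0(\Gamma)\simeq\ell_\infty$, while $\Lip_0(\Z^2)\co\Lip_0(G)$. As $\ell_\infty$ is prime, $\Lip_0(G)\not\simeq\ell_\infty$.
\end{proof}

\begin{cor}
\begin{enumerate}[(a)]
\item Let $\Gamma$ be any finitely generated torsion-free nilpotent group, $G$ its Mal'cev closure and $G_\infty$ its associated Carnot group. Then $\Lip_0(\Gamma)\simeq\Lip_0(G)\simeq\Lip_0(G_\infty)$.
\item Let $\Gamma$ be a cocompact lattice in a nontrivial connected semisimple Lie group $G$ with finite centre. Then $\Lip_0(\Gamma)\simeq\Lip_0(G)$ if and only if the real rank of $G$ is at least $2$.
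\end{enumerate}
\end{cor}
\begin{proof}
(a) In dimension at most $2$ the groups are abelian. Otherwise $G$ and $G_\infty$ have polynomial growth of degree at least $3$, so Theorems A and B and (P4) apply.

(b) In rank at most $1$ the group is hyperbolic. In higher rank it contains quasi-flats and has exponential growth.
\end{proof}

\section{Questions}
Theorem B shows that $\Lip_0(\Gamma)$ and $\F(\Gamma)$ are far from being complete invariants of nilpotent groups, which was asked in \cite[Question 2]{CCD}. We do not know how much of the theorem survives outside Lie groups.

\begin{question}
Let $\Gamma$ be an infinite finitely presented group. Is $\Lip_0(\Gamma)\simeq\Lip_0(\Z^d)$ for some $d\in\{1,2,3\}$?
\end{question}

For nets in noncompact connected Lie groups, $\F(\Gamma)\simeq\ell_1$ characterizes hyperbolicity.

\begin{question}
Is every finitely presented group with $\F(\Gamma)\simeq\ell_1$ hyperbolic?
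\end{question}

\begin{thebibliography}{99}
\bibitem{AN1} G. Alessandrini, V. Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. 158 (2001).
\bibitem{AN2} G. Alessandrini, V. Nesi, \emph{Locally invertible $\sigma$-harmonic mappings}, Rend. Mat. Appl. (2018).
\bibitem{A} R. J. Aliaga, \emph{Isomorphisms between Lipschitz and Lipschitz-free spaces}, arXiv:2612.39652.
\bibitem{AM} R. J. Aliaga, R. Medina, \emph{Lipschitz extension and Lipschitz-free spaces over nets in normed spaces}, arXiv:2601.03131.
\bibitem{ANN} A. Andoni, A. Naor, O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{BS} M. Bonk, O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).
\bibitem{B} J. Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. 152 (1984).
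\bibitem{CCD} L. Candido, M. C\'uth, M. Doucha, \emph{Isomorphisms between spaces of Lipschitz functions}, J. Funct. Anal. 277 (2019).
\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).
\bibitem{Co} Y. de Cornulier, \emph{Dimension of asymptotic cones of Lie groups}, J. Topol. 1 (2008).
\bibitem{CD} M. C\'uth, M. Doucha, \emph{Projections in Lipschitz-free spaces induced by group actions}, Math. Nachr. 296 (2023).
\bibitem{G} C. Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, Forum Math. Sigma 13 (2025).
\bibitem{GK} G. Godefroy, N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003).
\bibitem{HN} P. H\'ajek, M. Novotn\'y, \emph{Some remarks on the structure of Lipschitz-free spaces}, Bull. Belg. Math. Soc. Simon Stevin 24 (2017).
\bibitem{He} E. Heintze, \emph{On homogeneous manifolds of negative curvature}, Math. Ann. 211 (1974).
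\bibitem{HW} R. Huang, Z. Wang, \emph{On the entire self-shrinking solutions to Lagrangian mean curvature flow}, Calc. Var. Partial Differential Equations 41 (2011); arXiv:0911.2849.
\bibitem{J} W. B. Johnson, \emph{A complementably universal conjugate Banach space and its relation to the approximation problem}, Israel J. Math. 13 (1972).
\bibitem{Kal} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004).
\bibitem{Kas} B. S. Kashin, \emph{Diameters of some finite-dimensional sets and classes of smooth functions}, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).
\bibitem{Kau} P. L. Kaufmann, \emph{Products of Lipschitz-free spaces and applications}, Studia Math. 226 (2015).
\bibitem{L} T. J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. 10 (2000).
\bibitem{LS} U. Lang, T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).
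\bibitem{NS} A. Naor, G. Schechtman, \emph{Planar earthmover is not in $L_1$}, SIAM J. Comput. 37 (2007).
\bibitem{P} D. Preiss, \emph{Differentiability of Lipschitz functions on Banach spaces}, J. Funct. Anal. 91 (1990).
\end{thebibliography}
\end{document}
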